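\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks[2]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\renewcommand{\P}{\mathbf P}
\newcommand{\I}{\mathbf I}
\newcommand{\W}{\mathcal W}
\newcommand{\LL}{\mathcal L}
\newcommand{\RR}{\mathcal R}
\newcommand{\HH}{\mathcal H}
\newcommand{\ind}{\mathbf 1}
\newcommand{\les}{\lesssim}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\Ld}{\Lambda}
\newcommand{\nb}{\nabla}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}
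\DeclareMathOperator{\Id}{Id}

\begin{document}

\title[The focusing $\Phi^4_4$ measure]{A non-trivial continuum limit for the focusing $\Phi^4$ measure in four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct the focusing (negative coupling) $\Phi^4$ measure in four-dimensional Euclidean quantum field theory, for a large but finite number of components. The lattice Gibbs measures, restricted to a potential well around zero, converge on every torus as the mesh tends to zero, and they have translation invariant limit points on $\R^4$. All these limits are singular with respect to every stationary Gaussian measure, and the asymptotically free running coupling can be read off from a single sample. On the torus the well can be enlarged indefinitely, which gives a $\sigma$-finite, translation invariant and reflection positive measure. The proof combines a truncated Polchinski equation with a Gaussian bridge argument, and needs no large field expansion.
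\end{abstract}

\maketitle
\tableofcontents
\setlength{\parindent}{0mm}
\setlength{\parskip}{6pt}

\section{Introduction}

\subsection{Main results}
In this paper, we construct the focusing $\Phi^4$ measure in dimension four, formally given by
\begin{align}\label{formal}
d\rho(\phi)=Z^{-1}e^{-H(\phi)}\prod_x d\phi(x),\qquad
H(\phi)=\frac12\int\phi\cdot(1+r-\Delta)\phi\,dx-\frac\lambda4\int|\phi|^4dx .
\end{align}
Here $\phi$ takes values in $\R^n$ and $\lambda>0$, so that $H$ is unbounded from below.

Lebowitz--Rose--Speer \cite[Remark 5.2]{LRS} asked whether constructive field theory can treat such Hamiltonians. The usual remedy is a cutoff or a taming of the $L^2$-norm. It is understood up to the sharp threshold on the circle, by Oh--Sosoe--Tolomeo \cite{OST}, and for the cubic interaction on $\T^2$, by Barashkov--Seong--Sosoe \cite{BSS}. It also works for a weak cubic interaction on $\T^3$ \cite{OOT}. For the quartic interaction it fails already in dimension two \cite{BS,OSeoT}.

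Yet the focusing sign matters most in dimension four. With the defocusing sign, the continuum limits are expected to be Gaussian, and for $n=1$ this is a theorem of Aizenman--Duminil-Copin \cite{ADC}. With the focusing sign, as Symanzik \cite{Sym} observed, the model is asymptotically free. Its effective coupling at frequency $e^t$ should be close to
\begin{align*}
g_t=\frac{g}{1+\beta gt},\qquad \beta=\frac{n+8}{8\pi^2},
\end{align*}
where $g>0$ is the coupling at unit scale. The planar version of this theory was constructed by 't~Hooft \cite{tH} and Rivasseau \cite{Riv}. Gaw\c edzki--Kupiainen \cite{GK} constructed a hierarchical version by analytic continuation in the coupling, and indicated an extension to the standard propagator which may violate reflection positivity. These works construct correlation functions, but no positive measure of the form \eqref{formal}. The closest result is due to Ferdinand \cite{Fer}, who recently solved the Langevin equation for \eqref{formal} on $\T^4$, for large $n$, up to a short random time and from Gaussian initial data. An equilibrium measure is not constructed there, and is not expected to exist \cite[Remark 1.5]{Fer}. We show that it does exist, as a $\sigma$-finite measure and as a metastable probability measure.

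Our starting point is the mechanism in \cite{BSS}, where a concentrating soliton, placed at the best of many nearly independent positions, destroys the measure. In dimension four the soliton of width $e^{-t}$ is the Sobolev optimizer. Its height is of order
\begin{align*}
h_t=e^tg_t^{-1/2},
\end{align*}
and its energy is of order $1/g_t\ge\beta t$. It has about $e^{4t}$ positions per unit volume. For large $n$ the energy should therefore beat the entropy at all scales at once.

This suggests the following definition. Fix a smooth non-increasing function $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,\frac14]$ and $\chi=0$ on $[1,\infty)$. For $N\in\N$ and $L\in2\N$, let $\Ld=N^{-1}\Z^4/L\Z^4$, with the nearest neighbour Laplacian $\Delta$ and $\int dx=N^{-4}\sum_x$. Set $\P_t=\chi(e^{-2t}(1-\Delta))$ and, for integers $\tau\ge0$,
\begin{align*}
\W^\tau=\big\{\phi:\ \|\P_j\phi\|_{L^\infty}\le\kappa h_j\ \text{ for all integers } j\ge\tau\big\},\qquad \W=\W^0 .
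\end{align*}
Thus the \emph{well} $\W$ consists of the fields that stay below a fixed fraction of the soliton height at every scale. We use the same definitions on $\T^4_L=\R^4/L\Z^4$ and on $\R^4$. Let $H_N$ be the Hamiltonian \eqref{formal} on $\Ld$ with parameters $r_N,\lambda_N$, and set
\begin{align*}
d\nu_{N,L}=Z_{N,L}^{-1}e^{-H_N(\phi)}\prod_{x\in\Ld}d\phi(x),\qquad \rho_{N,L}=\ind_{\W}\,\nu_{N,L},
\end{align*}
where $Z_{N,L}$ makes $\rho_{N,L}$ a probability measure. Finally, define $G$ on $\R^4$ by $\widehat G(\xi)=\chi(|\xi|^2)|\xi|^{-2}$, and define the empirical moments of the first component of the field by
\begin{align*}
M_{k,j}(\phi)=\int_{[0,1]^4}\big(e^{-j}\P_j\phi^1\big)^kdx .
\end{align*}

\begin{theorem}\label{THM:1}
There exist $n_0,\kappa,c>0$, depending only on $\chi$, with the following property. Let $n\ge n_0$ and let $g>0$ be sufficiently small, depending on $n$. Then there are $r_N\in\R$ and $\lambda_N>0$, independent of $L$, such that $\lambda_N\log N\to1/\beta$ and the following hold.
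\begin{itemize}
\item[(i)] \textup{(Continuum limit)} For every $L$, the measures $\rho_{N,L}$ converge weakly on $H^{-2}(\T^4_L)$, as $N\to\infty$, to a probability measure $\rho_L$. It is invariant under translations and under $O(n)$.

\item[(ii)] \textup{(Infinite volume)} After periodic extension, the measures $\rho_L$ have weak limit points on $\mathcal S'(\R^4)$ as $L\to\infty$. These are probability measures with the same invariances.

\item[(iii)] \textup{(Non-triviality)} Let $\rho$ be any $\rho_L$ or any limit point in \textup{(ii)}. Then, for $\rho$-almost every $\phi$,
\begin{align}\label{AF}
\lim_{j\to\infty}\ j\bigg(\frac{M_{4,j}(\phi)}{M_{2,j}(\phi)^2}-3\bigg)=\frac{48\pi^2}{n+8}\cdot\frac{\|G\|_{L^4}^4}{\|G\|_{\dot H^1}^4}>0 .
\end{align}
Moreover, $\rho$ is singular with respect to every translation invariant Gaussian measure.

\item[(iv)] \textup{(Metastability)} Let $L\le e^{c/g}$. Then, for all $N$ and $j$,
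\begin{align*}
\rho_{N,L}\big(\|\P_j\phi\|_{L^\infty}>\tfrac14\kappa h_j\big)\le e^{-c/g_j}.
\end{align*}
Start the lattice wave equation $\partial_s^2\phi+(1+r_N-\Delta)\phi=\lambda_N|\phi|^2\phi$ from $\rho_{N,L}$, with an independent white noise as velocity. With probability at least $1-e^{-c/g}$, the solution stays in $\W$ up to time $e^{c/g}$.
\end{itemize}
\end{theorem}

The limit \eqref{AF} says that the excess kurtosis at frequency $e^j$ is asymptotically a fixed multiple of $g_j$. This is an almost sure form of asymptotic freedom. It is not an effect of the restriction to $\W$: on a torus, a conditioned Gaussian measure would be absolutely continuous with respect to a Gaussian one.

On the torus, the restriction can be lifted on any finite range of scales, and the resulting measure is reflection positive. Let $\theta$ be the reflection $x_1\mapsto-x_1$. Let $\mathcal A^+$ be the $\sigma$-algebra generated by the field tested against smooth functions with compact support in $\T^+=\{0<x_1<L/2\}$.

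\begin{theorem}\label{THM:2}
In the setting of Theorem \ref{THM:1}, for every $L$ there is a $\sigma$-finite measure $\nu_L$, carried by $\bigcup_\tau\W^\tau$, such that for every $\tau$
\begin{align*}
\ind_{\W^\tau}\nu_{N,L}\longrightarrow\ind_{\W^\tau}\nu_L
\end{align*}
weakly, as finite measures on $H^{-2}(\T^4_L)$. It is invariant under translations, $\theta$ and $O(n)$, and \eqref{AF} holds $\nu_L$-almost everywhere. For every real $\mathcal A^+$-measurable $F$,
\begin{align}\label{RP}
\int F(\phi)F(\theta\phi)\,d\nu_L(\phi)\ge0
\end{align}
whenever the integral converges absolutely. There are $\mathcal A^+$-measurable functions $0\le\Theta_\tau\uparrow1$ such that this is the case for $F\Theta_\tau$, for every bounded $F$.
\end{theorem}

We divide the proof into five steps.
\begin{itemize}
\item[(i)] (\textbf{Truncated flow}): In Proposition \ref{PROP:flow} we solve the Polchinski equation with its loop term omitted on vertices of order greater than a small absolute multiple of $1/g_t$. This system is a contraction.

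\item[(ii)] (\textbf{Energy against entropy}): The truncation error (Proposition \ref{PROP:V}) and the probability of a large field (Proposition \ref{PROP:small}) are both of order $e^{4t}e^{-c'/g_t}$ per unit volume, with $c'$ independent of $n$. For large $n$ this is integrable in $t$. Only estimates of this form require $n$ to be large.

\item[(iii)] (\textbf{Gaussian bridge}): The well constrains only the final field, whereas the flow needs the whole path in the scale parameter to be small. The two differ by a Gaussian bridge that is independent of the final field. Cutting off the bridge therefore changes nothing but the normalization. This gives an exact representation of the Gibbs measure (Proposition \ref{PROP:rep}).

\item[(iv)] (\textbf{Fourth cumulant}): In Proposition \ref{PROP:cum} we compute the fourth cumulant at frequency $e^j$. Gaussian concentration transfers the result to single samples of $\rho_L$, uniformly in the volume.

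\item[(v)] (\textbf{Half-space cutoffs}): Lemma \ref{LEM:rough} shows that the field may be multiplied by the indicator of a half-torus. This allows us to replace the well by a reflection positive cutoff.
\end{itemize}

\subsection{Remarks on the main results}

\begin{remark}\rm
Some restriction is unavoidable, since $\nu_{N,L}$ has infinite mass. We do not claim the Osterwalder--Schrader axioms. Reflection positivity is proved for $\nu_L$, not for the probability measures in Theorem \ref{THM:1}. We also do not prove uniqueness or rotation invariance of the limit points on $\R^4$.
\end{remark}

\begin{remark}\rm
Our $n_0$ is far from optimal. The soliton has energy $8\pi^2/(3g_t)$, so heuristically its density at scale $t$ is $e^{4t-(n+8)t/3}$. This suggests that Theorem \ref{THM:2} holds for $n>4$, with a suitable well, and fails for $n<4$. We prove neither. The dynamical version of this heuristic appears in \cite[Remark 1.4]{Fer}.
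\end{remark}

\begin{remark}\rm
The flow equation is due to Polchinski \cite{Pol}, and its treatment by norm inequalities goes back to Brydges--Kennedy \cite{BK}. Duch \cite{Duch} solved it by a fixed point argument for the fermionic Gross--Neveu model. Stochastic equations in the scale parameter are surveyed in \cite{BBD}. They are combined with Girsanov's theorem in \cite{BG}, and with approximate solutions of the flow in \cite{DFG,GM}. The use of large $n$ to let the order of an expansion grow with the scale appears in \cite{Fer}. A $\sigma$-finite focusing measure was constructed for $\Phi^3_3$ in \cite{OOT}. For other approaches to non-trivial scalar fields in dimension four, see \cite{Kop} (non-polynomial bare actions), \cite{Rom} (complex contours) and \cite{OTTW} (radial fields).
\end{remark}

\section{Notations and scale decomposition}

\subsection{Notations}
The letter $C$ denotes \emph{absolute} constants, which depend only on $\chi$. The constants in $\les$ and $O(\cdot)$ may also depend on $n$, but not on $g$, $N$, $L$ or the scale. We always take $g$ small depending on $n$. In particular,
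\begin{align}\label{slow}
g_t\le g_s\le(1+t-s)g_t,\qquad h_s\le e^{s-t}h_t\quad(s\le t),\qquad h_{t+2}\le10h_t .
\end{align}
We write $E_N=N^{-1}\Z^4$. We allow $N=\infty$, in which case $E_N=\R^4$ and $\Ld=\T^4_L$. A lattice field is regarded as an element of $H^{-2}(\T^4_L)$ by trigonometric interpolation with frequencies in $[-\pi N,\pi N]^4$, boundary coefficients being shared equally among equivalent frequencies. All other operations on lattice fields are those of the lattice. The symbol $\nb$ denotes the $L^2(\Ld)$-gradient of a functional. Spatial norms are written $\|\cdot\|_{L^q}$, and $\|\cdot\|_q$ is the norm of $L^q(\PP)$.

\subsection{Scale decomposition}
Let $D=1-\Delta$. Its symbol is $\omega(\xi)=1+4N^2\sum_i\sin^2(\xi_i/2N)$, or $1+|\xi|^2$ if $N=\infty$. Define $T\in(0,\infty]$ by $e^{2T}=4(1+16N^2)$, and set
\begin{align*}
C_t=D^{-1}\P_t,\qquad \dot C_t=-2e^{-2t}\chi'(e^{-2t}D)\ge0 .
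\end{align*}
Then $\P_0=0$, and $\P_t=\Id$ for $t\ge T$. Let $\HH_t$ be the spectral subspace $\{D\le e^{2t}\}$ of $L^2(\Ld)$. It contains the ranges of $\P_t$ and $\dot C_t$, and
\begin{align}\label{spec}
\P_{t+1}=\Id\text{ on }\HH_t,\qquad \P_t\dot C_s=0\ \ (s\ge t+1),\qquad \widehat{\dot C_s}=0\text{ near }\xi=0\ \ (s\ge1).
\end{align}
We use the same letter for a multiplier and for its kernel on $E_N$. A superscript $\Ld$ denotes the periodized kernel.

\begin{lemma}\label{LEM:ker}
Let $\psi\in C_c^\infty([0,\infty))$ and $0\le t\le T$. The kernel of $\psi(e^{-2t}D)$ is the restriction to $E_N$ of a smooth function $J$ on $\R^4$ with
\begin{align*}
|\partial^\alpha J(x)|\le C_\psi e^{(4+|\alpha|)t}(1+e^t|x|)^{-20},\qquad|\alpha|\le4 .
\end{align*}
For fixed $t$, these derivatives converge uniformly, as $N\to\infty$, to those of the continuum kernel.
\end{lemma}

\begin{proof}
Take $\zeta\in C_c^\infty((-\frac32\pi,\frac32\pi)^4)$ whose $2\pi\Z^4$-translates sum to one. Let $J$ be the inverse Fourier transform on $\R^4$ of $\zeta(\xi/N)\psi(e^{-2t}\omega(\xi))$. On the support of the first factor we have $|\xi|^2\le C\omega(\xi)$. Since also $e^t\le CN$, the symbol, as a function of $e^{-t}\xi$, is supported in a fixed ball and has bounded derivatives of every order. It converges smoothly as $N\to\infty$.
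\end{proof}

By the lemma we can fix an absolute constant $A\ge1$ such that, for all $t\ge0$,
\begin{align}\label{A}
\|\P_t\|_{L^1}\le A,\qquad 2\|\dot C_t\|_{L^\infty}\le Ae^{2t},\qquad 4\int_{E_N}(1+e^t|x|)^5|\dot C_t(x)|dx\le Ae^{-2t}.
\end{align}
We then fix
\begin{align*}
K=200A,\qquad \kappa=\frac1{12AK},\qquad \delta=\frac{\kappa}{44A}.
\end{align*}

\section{Effective potential}

In this section, we construct an approximate solution of the Polchinski equation, uniformly in $N\le\infty$. Here $n\ge1$ is arbitrary.

\subsection{Vertices}
A \emph{vertex of order $p\ge1$} is a complex measure $v$ on the configurations $y=(y_1,\dots,y_{2p})\in E_N^{2p}$ modulo translations. We use representatives with $y_1=0$. We call the $y_i$ legs, and we call $y_{2i-1}$ and $y_{2i}$ partners. Set
\begin{align*}
v(\phi)=\int_\Ld dx\int v(dy)\prod_{i=1}^p\phi(x+y_{2i-1})\cdot\phi(x+y_{2i}),\qquad
\|v\|_t=e^{(2p-4)t}\int(1+e^t\diam y)^5|v|(dy).
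\end{align*}
Then
\begin{align}\label{eval}
|v(\phi)|\le(Le^t)^4\|v\|_t\,\big(e^{-t}\|\phi\|_{L^\infty}\big)^{2p}.
\end{align}
All our vertices are invariant under signed permutations of the four coordinates. We always average them over the relabellings of legs that preserve partners. The unit mass at $y=0$ is denoted by $\I_p$, so that $\I_p(\phi)=\int|\phi|^{2p}$. We also set $\I_1'=\Delta\delta_0$, so that $\I_1'(\phi)=\int\phi\cdot\Delta\phi$.

We need three operations. None of them depends on $L$.

\emph{Loops.} For $p\ge2$, choose two legs of $v$, multiply by $\dot C_t(y_i-y_{i'})$, and forget these two legs. If they were partners, multiply by $n$. Otherwise their partners become partners. The sum over all unordered pairs of legs is $\LL_tv$, a vertex of order $p-1$. If $\dot C_t^\Ld$ is used in place of $\dot C_t$, this operation represents the differential operator $\LL_t^\Ld=\frac12\operatorname{Tr}(\dot C_t\nb^2)$.

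\emph{Trees.} Choose a leg of $v$ and a leg of $w$, and place the two configurations so that these legs differ by $z$. Integrate against $\dot C_t(z)dz$ over $E_N$, forget the two legs, and make their partners partners. The sum over all choices is $\{v,w\}_t$. It represents $\langle\nb v,\dot C_t\nb w\rangle$ on every torus.

\emph{Localization.} Let $\ell(v)=\int dv$ and, for $p=1$, let $\ell'(v)=\frac18\int|y_2|^2dv$. Set
\begin{align*}
\RR v=v-\ell(v)\I_1-\ell'(v)\I_1'\quad(p=1),\qquad \RR v=v-\ell(v)\I_2\quad(p=2).
\end{align*}
Let $\Pi_t$ convolve each leg with $\P_{t+1}$. By \eqref{spec}, $(\Pi_tv)(\phi)=v(\phi)$ for $\phi\in\HH_t$. Note that $\Pi_t\I_1'$ is a measure even when $N=\infty$.

\begin{lemma}\label{LEM:ops}
Let $v,w$ have orders $p,q$, and let $0\le t\le s\le T$. Then
\begin{gather}
\|\LL_tv\|_t\le Ap(n+p)\|v\|_t,\qquad \|\{v,w\}_t\|_t\le Apq\|v\|_t\|w\|_t,\label{op1}\\
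\|v\|_t\le e^{-(2p-4)(s-t)}\|v\|_s,\qquad \|\Pi_t\RR v\|_t\le Ce^{-(s-t)}\|v\|_s\quad\text{if }p\le2.\label{op2}
\end{gather}
Moreover, $|\ell(v)|\le e^{(4-2p)t}\|v\|_t$, $|\ell'(v)|\le\|v\|_t$, and $e^{2t}\|\Pi_t\I_1\|_t+\|\Pi_t\I_1'\|_t\le C$. The first bound in \eqref{op2} holds for every $p$.
\end{lemma}

\begin{proof}
There are $p$ pairs of partners and $2p(p-1)$ other pairs of legs, and a tree has $4pq$ terms. Forgetting legs decreases the diameter, and the weight is submultiplicative under joining. Hence \eqref{op1} follows from \eqref{A}. The other claims, except for the bound on $\Pi_t\RR v$, follow from the definitions and Lemma \ref{LEM:ker}.

Put $d=e^t\diam y$. For $p=2$, Lemma \ref{LEM:ker} gives
\begin{align*}
\|\Pi_t(\delta_y-\delta_0)\|_t\le Cd(1+d)^4\le Ce^{t-s}(1+e^s\diam y)^5 .
\end{align*}
Here we use the gradient bound if $d\le1$, and we bound the two terms separately if $d>1$. Now integrate against $|v|$.

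For $p=1$, the vertex $\Pi_tv$ has density $\int J(x-y_2)v(dy)$, where $J$ is the kernel of $\P_{t+1}^2$. Expand $J(x-y_2)$ to third order in $y_2$. By cubic symmetry, the Taylor polynomial integrates to $\ell(v)J+\ell'(v)\sum_i\partial_i^2J$. Separating $d\le1$ and $d>1$ as before, we see that the remainder has norm at most
\begin{align*}
Ce^{-2t}\int d^4(1+d)|v|(dy)\le Ce^{2(t-s)}\|v\|_s .
\end{align*}
Replacing $\sum_i\partial_i^2J$ by $\Delta J$ costs at most $C|\ell'(v)|e^{2t}N^{-2}\le Ce^{2(t-s)}\|v\|_s$, because $e^s\le CN$.
\end{proof}

\subsection{The truncated flow}
For a family of vertices $v_{p,t}$, set
\begin{align}\label{Q}
Q_{p,t}=\ind_{\{(p+1)g_t\le K^{-2}\}}\LL_tv_{p+1,t}-\frac12\sum_{q+r=p+1}\{v_{q,t},v_{r,t}\}_t,\qquad
m_p(t)=\frac{8K^{p-2}g_t^{p-1}}{p^3}.
\end{align}

\begin{proposition}\label{PROP:flow}
For every $N\le\infty$ there are real vertices $v_{p,t}$ and a function $\wt g_t$, $0\le t\le T$, such that
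\begin{align}
v_{p,t}&=\int_t^TQ_{p,s}ds\qquad(p\ge3),\label{e3}\\
v_{2,t}&=-\tfrac14\wt g_t\I_2+\int_t^T\Pi_t\RR Q_{2,s}ds,\qquad \partial_t\wt g_t=4\ell(Q_{2,t}),\qquad \wt g_0=g,\label{e2}\\
v_{1,t}&=-\int_0^t\ell(Q_{1,s})ds\ \Pi_t\I_1+\int_t^T\ell'(Q_{1,s})ds\ \Pi_t\I_1'+\int_t^T\Pi_t\RR Q_{1,s}ds.\label{e1}
\end{align}
They satisfy
\begin{align}\label{bds}
|\wt g_t-g_t|\le g_t^{1.5},\quad \|v_{1,t}\|_t\le g_t^{0.7},\quad \|v_{2,t}+\tfrac14\wt g_t\I_2\|_t\les g_t^{1.7},\quad \|v_{p,t}\|_t\le m_p(t)\ \ (p\ge2).
\end{align}
For fixed $p$ and $t$, the measure $v_{p,t}$ converges weakly, as $N\to\infty$, to its value at $N=\infty$.
\end{proposition}

\begin{proof}
We first separate two explicit terms. Write
\begin{gather*}
\wt g_t=g_t+\gamma_t,\qquad v_2=-\tfrac14\wt g\,\I_2+u_2+w_2,\qquad v_3=u_3+w_3,\\
u_{2,t}=\frac14\int_t^T\wt g_s\,\Pi_t\RR\{v_{1,s},\I_2\}_s\,ds,\qquad u_{3,t}=-\frac1{32}\int_t^T\wt g_s^{\,2}\{\I_2,\I_2\}_s\,ds .
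\end{gather*}
The unknown is $\mathbf x=(\gamma,v_1,w_2,w_3,v_4,v_5,\dots)$, with $\gamma$ of class $C^1$ and the vertices norm continuous in $t$. These unknowns form a complex Banach space with norm
\begin{align*}
\sup_t\max\bigg\{\frac{|\gamma_t|}{g_t^{1.5}},\frac{|\dot\gamma_t|}{g_t^{1.6}},\frac{\|v_{1,t}\|_t}{g_t^{0.7}},\frac{\|w_{2,t}\|_t}{g_t^{1.8}},\frac{\|w_{3,t}\|_t}{g_t^{2.6}},\sup_{p\ge4}\frac{\|v_{p,t}\|_t}{m_p(t)}\bigg\}.
\end{align*}
Define a map $\mathbf x\mapsto\mathbf x^+$ as follows. The vertices $v_1^+$ and $v_p^+$, $p\ge4$, are the right-hand sides of \eqref{e1} and \eqref{e3}, and
\begin{gather*}
w_{2,t}^+=\int_t^T\Pi_t\RR Q_{2,s}ds-u_{2,t},\qquad w_{3,t}^+=\int_t^TQ_{3,s}ds-u_{3,t},\\
\gamma_t^+=g_t^2\int_0^tg_s^{-2}\mathcal E_s\,ds,\qquad \mathcal E_s=4\ell(Q_{2,s})+\beta g_s^2+2\beta g_s\gamma_s .
\end{gather*}
Since $\dot g_t=-\beta g_t^2$, a fixed point solves \eqref{e3}--\eqref{e1}.

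We claim that the unit ball is mapped into the ball of radius $\frac14$. Let $\mathbf x$ lie in the unit ball. Then $|\wt g_t|\le2g_t$, and Lemma \ref{LEM:ops} gives $\|u_{2,t}\|_t\les g_t^{1.7}$ and $\|u_{3,t}\|_t\le Ag_t^2/4$. Hence all the bounds \eqref{bds} hold. For small $g$, the indicator in \eqref{Q} equals one when $p\le3$.

\emph{Step 1: orders $p\ge4$.} The loop term of $Q_p$ is present only if $(p+1)g_t\le K^{-2}$. Its norm is then at most
\begin{align*}
A(p+1)(n+p+1)m_{p+1}\le A(n+p+1)Kg_t\,pm_p\le\big(A/K+AKng\big)pm_p .
\end{align*}
The trees containing $v_1$ contribute at most $Ag^{0.7}pm_p$. The other trees contribute at most
\begin{align*}
32AK^{p-3}g_t^{p-1}\sum_{\substack{q+r=p+1\\ q,r\ge2}}\frac1{q^2r^2}\le32AK^{p-3}g_t^{p-1}\frac8{p^2}=\frac{32A}K\,pm_p .
\end{align*}
Therefore $\|Q_{p,t}\|_t\le\frac14pm_p(t)$. Since $m_p$ decreases in $t$ and $2p-4\ge p$, \eqref{op2} gives $\|v_{p,t}^+\|_t\le\frac14m_p(t)$.

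\emph{Step 2: orders $3$ and $2$.} We have
\begin{align*}
Q_3=\LL v_4-\{v_1,v_3\}-\tfrac12\{v_2,v_2\},\qquad Q_2=\LL v_3-\{v_1,v_2\}.
\end{align*}
By \eqref{op1} and \eqref{bds},
\begin{align*}
\big\|Q_{3,t}+\tfrac1{32}\wt g_t^{\,2}\{\I_2,\I_2\}_t\big\|_t\les g_t^{2.7},\qquad \big\|Q_{2,t}-\tfrac14\wt g_t\{v_{1,t},\I_2\}_t\big\|_t\les g_t^2 .
\end{align*}
Hence $\|w_{3,t}^+\|_t\les g_t^{2.7}$ and $\|w_{2,t}^+\|_t\les g_t^2$, by \eqref{op2}.

\emph{Step 3: order $1$.} Here $Q_1=\LL v_2-\frac12\{v_1,v_1\}$ has norm $O(g_t)$. By \eqref{slow} and Lemma \ref{LEM:ops}, the first and third terms of \eqref{e1} have norm $O(g_t)$.

The second term needs a cancellation. Since $\LL_s\I_2$ is a multiple of $\I_1$, we have $\ell'(\LL_s\I_2)=0$. Thus $|\ell'(Q_{1,s})|\les g_s^{1.4}$, and we use this for $s\le1$. Now let $s\ge1$. The functional $\ell'$ vanishes on any vertex whose Fourier transform is constant near the origin. By \eqref{spec}, this applies to $\{v_1,v_1\}_s$. It also applies to $\LL_su_{2,s}$. Indeed, for $r\ge s$ the vertex $\{v_{1,r},\I_2\}_r$ is
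\begin{align*}
\int|\phi|^2\phi\cdot(J*\phi)\,dx,\qquad J=8\dot C_r*v_{1,r},
\end{align*}
and $\widehat J$ vanishes near the origin. So this vertex has mass zero and is fixed by $\RR$. Applying $\LL_s\Pi_s$ gives a vertex with Fourier transform $\widehat\P_{s+1}^2(c'+c''\widehat J\,)$ for some constants $c',c''$. The two terms arise according as the leg carrying $J$ is contracted or not. This transform is constant near the origin.

Consequently $\ell'(Q_{1,s})=\ell'(\LL_sw_{2,s})=O(g_s^{1.8})$ for $s\ge1$. Since $\int_t^\infty g_s^{1.8}ds\les g_t^{0.8}$, we obtain $\|v_{1,t}^+\|_t\les g_t^{0.8}$.

\emph{Step 4: the coupling.} Let $s\ge t\ge1$. Then $\ell(\{v_1,v_2\}_t)=0$, because $\int\dot C_t=0$. Next,
\begin{align*}
\{\I_2,\I_2\}_s(\phi)=16\iint\dot C_s(x-x')|\phi(x)|^2\phi(x)\cdot\phi(x')|\phi(x')|^2dxdx'.
\end{align*}
Contracting two legs at the same point gives a vertex of mass zero, because $\int\dot C_s=0$. Among the nine other pairs, exactly one is a pair of partners. Thus $\ell(\LL_t\{\I_2,\I_2\}_s)=16(n+8)\langle\dot C_t,\dot C_s\rangle$, with the inner product of $L^2(E_N)$, and
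\begin{align*}
4\ell(Q_{2,t})=-2(n+8)\int_t^T\wt g_s^{\,2}\langle\dot C_t,\dot C_s\rangle ds+O(g_t^{2.6}).
\end{align*}
The inner product is bounded and vanishes for $s\ge t+1$. For $s\le t+1$ we have $\wt g_s^{\,2}=\wt g_t^{\,2}+O(g_t^{2.6})$.

Set $\Psi(u)=-2\chi'(u)(1-\chi(u))/u$. Since $\int_t^T\dot C_sds=D^{-1}(1-\P_t)$, Plancherel's identity gives
\begin{align*}
\int_t^T\langle\dot C_t,\dot C_s\rangle ds&=\int_{|\xi_i|\le\pi Ne^{-t}}\Psi\big(e^{-2t}\omega(e^t\xi)\big)\frac{d\xi}{(2\pi)^4}\\
&=\frac1{16\pi^2}\int_0^\infty u\Psi(u)du+O(e^{-t}+e^{t-T}).
\end{align*}
The last integral equals one. Hence
\begin{align*}
4\ell(Q_{2,t})=-\beta\wt g_t^{\,2}+O\big(g_t^{2.6}+g_t^2(e^{-t}+e^{t-T})\big),
\end{align*}
and therefore
\begin{align*}
|\mathcal E_t|\les g_t^{2.6}+g_t^{1.7}e^{-t}+g_t^2e^{t-T}.
\end{align*}
This also holds for $t\le1$, since $\|Q_{2,t}\|_t\les g_t^{1.7}$. Using $\int_0^tg_s^{0.6}ds\les g_t^{-0.4}$, we obtain $|\gamma_t^+|\les g_t^{1.6}$. Then $|\dot\gamma_t^+|=|\mathcal E_t-2\beta g_t\gamma_t^+|\les g_t^{1.7}$.

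Each bound in Steps 2--4 gains a factor $g_t^{0.1}$ over the norm. The claim follows for small $g$.

\emph{Step 5: the fixed point.} Each component of $\mathbf x^+$ is a continuous polynomial in $\mathbf x$. By Cauchy's estimate on complex lines, the map is $\frac13$-Lipschitz on the ball of radius $\frac14$. Its iterates starting from $0$ are real, and they converge to a fixed point uniformly in $N$.

It remains to show that each iterate converges weakly as $N\to\infty$, for each $t$. For measures with uniformly bounded $\|\cdot\|_0$-norms, weak convergence is preserved by products, by linear images, and by multiplication with uniformly convergent bounded continuous functions. It also implies convergence of $\ell$ and $\ell'$. By Lemma \ref{LEM:ker}, all operations in the definition of $\mathbf x^+$ therefore pass to the limit for fixed $s$. The bounds in Steps 1--4 justify dominated convergence in $s$. Induction on the iterate completes the proof.
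\end{proof}

For finite $N$, we define the bare parameters by
\begin{align*}
\lambda_N=\wt g_T,\qquad r_N=-2\int_0^T\ell(Q_{1,s})ds .
\end{align*}
Since $T=\log N+O(1)$, \eqref{bds} gives $\lambda_N>0$ and $\lambda_N\log N\to1/\beta$.

\subsection{The error in the Polchinski equation}
On the ball $\mathcal B_t=\{\|\phi\|_{L^\infty}\le h_t/K\}$, set
\begin{align*}
V_t=\sum_{p\ge1}v_{p,t},\qquad R_t=\sum_{p\ge2}\big(\LL_t^\Ld v_{p,t}-\ind_{\{pg_t\le K^{-2}\}}\LL_tv_{p,t}\big),\qquad a_t=\LL_t^\Ld v_{1,t}.
\end{align*}
Here $a_t$ does not depend on $\phi$. By \eqref{eval} and \eqref{bds}, the series and their derivatives converge geometrically on a neighbourhood of $\mathcal B_t$.

\begin{proposition}\label{PROP:V}
\textup{(i)} There is a positive measure $\mathsf k_t$ on $E_N$, of mass at most $e^{2t}/(10A)$, such that pointwise
\begin{align*}
|\nb V_t(\phi)-\nb V_t(\phi')|\le\mathsf k_t*|\phi-\phi'|\qquad(\phi,\phi'\in\mathcal B_t).
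\end{align*}
\textup{(ii)} On $\mathcal B_t$ we have $|R_t|\les e^{-t}+(Le^t)^4\exp(-K^{-2}/g_t)$.

\textup{(iii)} For finite $N$, let $\wt V_t=\frac12r_N\I_1-\frac14\lambda_N\I_2+\sum_p\int_t^TQ_{p,s}ds$. On $\mathcal B_t\cap\HH_t$ we have $\wt V_t=V_t$ and, for almost every $t$,
\begin{align}\label{Pol}
\partial_t\wt V_t+\LL_t^\Ld\wt V_t=\tfrac12\langle\nb V_t,\dot C_t\nb V_t\rangle+a_t+R_t .
\end{align}
\end{proposition}

\begin{proof}
(i) The gradient $\nb v_{p,t}(\phi)(x)$ is a sum of $2p$ integrals of products of $2p-1$ values of $\phi$. Telescoping gives the inequality for $v_{p,t}$, with a measure of mass at most $4p^2e^{2t}\|v_{p,t}\|_t(K^2g_t)^{1-p}$. The total mass is at most
\begin{align*}
e^{2t}\Big(4g^{0.7}+\sum_{p\ge2}\frac{32}{pK^p}\Big)\le\frac{e^{2t}}{10A}.
\end{align*}

(ii) We have $\|\dot C_t^\Ld\|_{L^\infty}\le Ce^{2t}$. So \eqref{eval} gives $|\LL_t^\Ld v_{p,t}|\les(Le^t)^4K^{-p}$ on $\mathcal B_t$. Summing over $p>K^{-2}/g_t$ gives the second term. Next, Lemma \ref{LEM:ker} gives
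\begin{align*}
|\dot C_t^\Ld(x)-\dot C_t(x)|\le Ce^{2t}(Le^t)^{-5}(1+e^t|x|)^5,
\end{align*}
as one sees by treating $|x|\le L/2$ and $|x|>L/2$ separately. The last factor is absorbed by the weight in $\|v_{p,t}\|_t$. Hence $|\LL_t^\Ld v_{p,t}-\LL_tv_{p,t}|\les(Le^t)^{-1}K^{-p}$ on $\mathcal B_t$. Summing over $p$ gives the first term.

(iii) On $\HH_t$ we may omit $\Pi_t$ in \eqref{e2} and \eqref{e1}. The definitions of $\RR$, $\lambda_N$ and $r_N$ then give $V_t=\wt V_t$. The operator $\LL_t^\Ld$ differentiates only in directions belonging to $\HH_t$. Thus $\LL_t^\Ld\wt V_t=\LL_t^\Ld V_t$ there, and \eqref{Pol} follows from $\partial_t\wt V_t=-\sum_pQ_{p,t}$ and \eqref{Q}.
\end{proof}

\section{Stochastic representation of the Gibbs measure}

\subsection{A diffusion in the scale parameter}
Let $W$ be a cylindrical Wiener process on $L^2(\Ld;\R^n)$, and set $Y_t=\int_0^t\dot C_s^{1/2}dW_s$. Let $\pi_t$ act pointwise as the projection onto the ball of radius $h_t/K$. Set $b_t(\phi)=-\dot C_t\nb V_t(\pi_t\phi)$, with $b_t=0$ for $t>T$. For $\tau\in\{0,1,\dots,\infty\}$, let $X=X^\tau$ solve
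\begin{align}\label{SDE}
X_t=Y_t+\int_0^t\ind_{\{s\ge\tau\}}b_s(X_s)ds .
\end{align}
The drift is odd, commutes with translations and takes values in $\HH_t$. By Proposition \ref{PROP:V} and \eqref{A},
\begin{align}\label{Lip}
|b_t(\phi)-b_t(\phi')|\le\mathsf k_t'*|\phi-\phi'|,\qquad\text{where $\mathsf k_t'\ge0$ has mass at most }\tfrac1{10}.
\end{align}
On bounded intervals, \eqref{SDE} is thus a finite-dimensional Lipschitz equation, and $X_t\in\HH_t$. Each Fourier coefficient of $X_t$ is eventually constant. This defines $X_\infty$, and $\P_tX_\infty=\P_tX_{t+1}$.

Let $X_t^*(x)=\sup_{s\le t}|X_s(x)|$. The components of $Y_t(x)$ are independent Gaussian martingales with variance at most $Ce^{2t}$. By Doob's inequality, \eqref{Lip}, and the inequalities of Minkowski and Gronwall,
\begin{align}\label{mom}
\|X_t^*(x)\|_q\le C(\sqrt n+\sqrt q)e^t\qquad(q\ge2).
\end{align}
If $W$ is replaced by $W+\int_0^\cdot\vartheta_sds$, then $Y_t$ changes by at most $C\|\vartheta\|_{L^2_{s,x}}$ in $L^2(\Ld)$. By \eqref{Lip} and Gronwall's inequality, the new solution $X^\vartheta$ satisfies
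\begin{align}\label{CM}
\|X_t^\vartheta-X_t\|_{L^2}\le Ce^{t/10}\|\vartheta\|_{L^2_{s,x}}.
\end{align}
For a functional $\Phi(W)$, we write $\Lip(\Phi)$ for its Lipschitz constant under such shifts. We recall two results on Gaussian measures.

\begin{lemma}\label{LEM:Gauss}
\textup{(i) (Concentration \cite{Led})} For real $\Phi$ and $a\in\R$, we have $\E e^{a(\Phi-\E\Phi)}\le e^{a^2\Lip(\Phi)^2/2}$. Consequently $\|\Phi-\E\Phi\|_q\le C\sqrt q\Lip(\Phi)$. By Jensen's inequality, every bounded probability density $f$ satisfies
\begin{align*}
\E[f\Phi]\le\E\Phi+\Lip(\Phi)\sqrt{2\log\|f\|_\infty}.
\end{align*}
\textup{(ii) (Correlation inequality \cite{Roy})} For a centered Gaussian measure $\mu$ and closed symmetric convex sets $S_i$, we have $\mu(\bigcap_iS_i)\ge\prod_i\mu(S_i)$.
\end{lemma}

\subsection{Absence of large fields}

\begin{lemma}\label{LEM:sup}
For every $B\ge1$ there is $c_1(B)>0$, independent of $n$, with the following property. Let $u\ge0$ be a random field with $u\le|\P_{j+1}|*u$ and $\|u(x)\|_q\le B(\sqrt n+\sqrt q)e^j$ for all $x$ and all $q\ge2$. Then, for $g\le c_1/(2n)$ and every unit cube $\square$,
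\begin{align*}
\PP\Big(\sup_\square u>\tfrac1{20}\delta h_j\Big)\le e^{4j}e^{-c_1/g_j}.
\end{align*}
\end{lemma}

\begin{proof}
By Jensen's inequality and Lemma \ref{LEM:ker},
\begin{align*}
\sup_\square u^q\le CA^qe^{4j}\int_{E_N}(1+\operatorname{dist}(y,\square))^{-5}u(y)^qdy .
\end{align*}
This remains true for $j>T$, where $\P_{j+1}=\Id$ and $N\le e^j$. For $q\ge2n$, Markov's inequality bounds the probability by $e^{4j}(CB\sqrt{qg_j})^q$. Take $q=c_1/g_j$ with $CB\sqrt{c_1}=e^{-1}$.
\end{proof}

Let $c_1$ correspond to the constant in \eqref{mom}. We fix $c=\frac1{20}\min(c_1,K^{-2})$, and \emph{we choose $n_0$ so that $c\beta\ge1$ for $n\ge n_0$}. We increase $n_0$ once more in Section \ref{SEC:RP}. With $\eps_t=e^{-c/g_t}$, we then have
\begin{align}\label{eps}
\eps_t\le e^{s-t}\eps_s\quad(s\le t),\qquad |R_t|\les e^{-t}+(Le^t)^4\eps_t^{20}\quad\text{on }\mathcal B_t .
\end{align}

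\begin{proposition}\label{PROP:small}
For integers $S\ge0$, let $\Omega_S=\{\|X_t\|_{L^\infty}\le\delta h_t\text{ for all }t\ge S\}$. Then, uniformly in $N$ and $\tau$,
\begin{align*}
\PP(\Omega_S^c)\le(Le^S)^4\eps_S^{20},\qquad \PP(\Omega_0)\ge\exp(-2L^4\eps_0^{20}).
\end{align*}
\end{proposition}

\begin{proof}
By \eqref{spec} and \eqref{mom}, Lemma \ref{LEM:sup} applies to $X_j^*$. We have $h_j\le10h_t$ for $t\in[j-1,j]$. Hence the event
\begin{align}\label{cube}
\big\{|X_t(x)|\le\tfrac12\delta h_t\ \text{ for all }t\ge S,\ x\in\square\big\}
\end{align}
fails with probability at most $\sum_{j>S}e^{4j}\eps_j^{20}\le e^{4S}\eps_S^{20}$. A union bound over $L^4$ cubes gives the first claim.

For the second claim, consider \eqref{cube} with $S=0$ for the Gaussian process $Y=X^\infty$. These events are symmetric and convex. By Lemma \ref{LEM:Gauss}, they all hold with probability at least $(1-\eps_0^{20})^{L^4}$. In that case \eqref{Lip}, \eqref{slow} and Gronwall's inequality give $\|X_t^\tau\|_{L^\infty}\le\frac59\delta h_t$ for all $t$.
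\end{proof}

\subsection{The bridge argument}
For a path $Z$, define
\begin{align*}
\Xi(Z)=\chi\bigg(\sup_{t\ge0}\frac{\|Z_t-\P_tZ_{t+1}\|_{L^\infty}}{\kappa h_t}\bigg).
\end{align*}
On $\Omega_S$, by \eqref{slow}, \eqref{A} and the choice of $\delta$,
\begin{align}\label{inactive}
\|\P_tX_\infty\|_{L^\infty}\le\tfrac14\kappa h_t,\qquad \|X_t-\P_tX_{t+1}\|_{L^\infty}\le\tfrac14\kappa h_t\qquad(t\ge S).
\end{align}
In particular $\E\,\Xi(Y)>0$. For finite $N$, let $\mu_N$ be the law of $Y_T$, which is the free field with covariance $D^{-1}$. Set
\begin{align*}
d\widehat\nu_N=\E[\Xi(Y)]\exp\Big(\int_0^Ta_tdt-\wt V_T\Big)d\mu_N .
\end{align*}
This is a positive multiple of $\nu_{N,L}$. For $N\le\infty$, finite $\tau\le T$ and $X=X^\tau$, define the weight
\begin{align}\label{weight}
\mathbf w^\tau=\ind_{\W^\tau}(X_\infty)\,\Xi(X)\exp\Big(-V_\tau(\pi_\tau X_\tau)+\int_0^\tau a_tdt-\int_\tau^TR_t(\pi_tX_t)dt\Big).
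\end{align}
By \eqref{eps}, for fixed $g$, $\tau$ and $L$ this weight is bounded uniformly in $N$.

\begin{proposition}\label{PROP:rep}
For finite $N$, $\tau\le T$ and bounded measurable $F$,
\begin{align}\label{rep}
\int_{\W^\tau}F\,d\widehat\nu_N=\E\big[F(X_\infty^\tau)\,\mathbf w^\tau\big].
\end{align}
\end{proposition}

\begin{proof}
The covariance of $Y_t$ with $Y_T$ is $C_t=\P_tD^{-1}$, which is also the covariance of $\P_tY_T$ with $Y_T$. Hence the Gaussian process $Y_t-\P_tY_T=Y_t-\P_tY_{t+1}$ is independent of $Y_T$. Therefore
\begin{align}\label{rep1}
\int_{\W^\tau}Fd\widehat\nu_N=\E\Big[F(Y_T)\ind_{\W^\tau}(Y_T)\,\Xi(Y)\,e^{\int_0^Ta_tdt-\wt V_T(Y_T)}\Big].
\end{align}
Suppose that $Y_T\in\W^\tau$ and $\Xi(Y)\ne0$. Given $t\ge\tau$, choose an integer $j\in[t+1,t+2]$. Then $\P_t=\P_t\P_j$, and so
\begin{align*}
\|Y_t\|_{L^\infty}\le\kappa h_t+A\kappa h_j\le11A\kappa h_t<h_t/K .
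\end{align*}
Thus $Y_t$ lies in $\HH_t$ and in the interior of $\mathcal B_t$ for all $t\in[\tau,T]$.

Apply It\^o's formula to $\wt V_t(Y_t)$, from time $\tau$ up to the first exit from $\mathcal B_t$. The geometric convergence allows us to do this term by term. By \eqref{Pol}, on the above event,
\begin{align*}
e^{-\wt V_T(Y_T)}=\exp\Big(-V_\tau(Y_\tau)-\int_\tau^T\big(a_t+R_t(Y_t)\big)dt\Big)\,\mathcal M,
\end{align*}
where
\begin{align*}
\mathcal M=\exp\Big(\int_\tau^T\langle\vartheta_t,dW_t\rangle-\frac12\int_\tau^T\|\vartheta_t\|_{L^2}^2dt\Big),\qquad \vartheta_t=-\dot C_t^{1/2}\nb V_t(\pi_tY_t).
\end{align*}
The process $\vartheta$ is bounded. By Girsanov's theorem, $Y$ solves \eqref{SDE} under $\mathcal M\,d\PP$, and so it has the law of $X^\tau$. Inserting this in \eqref{rep1} gives \eqref{rep}.
\end{proof}

For $\tau=0$, the exponent in \eqref{weight} is $O(1+L^4\eps_0^{20})$. By \eqref{inactive}, the other two factors equal one on $\Omega_0$. Proposition \ref{PROP:small} then shows that, for $N\le\infty$,
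\begin{align}\label{dens}
f=\frac{\mathbf w^0}{\E\mathbf w^0}\qquad\text{satisfies}\qquad\log\|f\|_\infty\les1+L^4\eps_0^{20}.
\end{align}
For finite $N$, the measure $\rho_{N,L}$ is the law of $X^0_\infty$ under $f\,d\PP$.

\section{Continuum limit and metastability}\label{SEC:lim}

\subsection{Convergence of the measures}
In this subsection, we prove Theorem \ref{THM:1} (i) and (ii), and we construct $\nu_L$.

\begin{proof}[Proof of Theorem \ref{THM:1} \textup{(i)} and \textup{(ii)}]
Fix $L$ and $\tau$. Let $\widehat\nu^\tau$ be the finite measure defined by the right-hand side of \eqref{rep} for $N=\infty$. We show that $\ind_{\W^\tau}\widehat\nu_N\to\widehat\nu^\tau$. By Parseval's identity, the sets $\W^\tau$ lie in a bounded subset of $H^{-3/2}$ that does not depend on $N$. This set is precompact in $H^{-2}$. It is therefore enough to consider bounded continuous functions $F$ of finitely many Fourier coefficients.

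For an integer $S>\tau$, define $\mathbf w_S^\tau$ as in \eqref{weight}, but keep only the constraints $j\le S$ in $\W^\tau$, the scales $t\le S$ in $\Xi$, and the integral of $R_t$ up to $S$. By \eqref{inactive}, on $\Omega_S$ the two weights differ only by the factor $\exp(-\int_S^TR_t)$. By \eqref{eps} and Proposition \ref{PROP:small}, $\E|\mathbf w^\tau-\mathbf w_S^\tau|\to0$ as $S\to\infty$, uniformly over all $N\le\infty$ with $T\ge S$.

Now fix a large $S$. The variable $F(X_\infty)\mathbf w_S^\tau$ depends only on $X$ restricted to $[0,S+1]$. For all large $N$, this path takes values in one finite-dimensional space of trigonometric polynomials. We drive its Fourier modes by the same Brownian motions for all $N$.

For $\phi$ in this space, the quantities $b_t(\phi)$, $V_t(\pi_t\phi)$, $R_t(\pi_t\phi)$ and $a_t$ converge as $N\to\infty$. Indeed, the vertices converge weakly, the kernels converge by Lemma \ref{LEM:ker}, the sums over $\Ld$ are Riemann sums of equicontinuous functions, and the series in $p$ converge uniformly. These quantities are also bounded and Lipschitz in $\phi$, uniformly in $N$. By Gronwall's inequality, $X$ converges in probability, uniformly on $[0,S+1]$.

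For $N=\infty$, Girsanov's theorem shows that the law of $\P_jX_{j+1}$ is absolutely continuous with respect to a centered finite-dimensional Gaussian law. Hence $\PP(\|\P_jX_\infty\|_{L^\infty}=\kappa h_j)=0$, and the indicators converge in probability as well. Thus $\E[F(X_\infty)\mathbf w_S^\tau]$ converges, and so $\ind_{\W^\tau}\widehat\nu_N\to\widehat\nu^\tau$.

The same argument at level $\tau+1$, with $F$ multiplied by the indicator of $\{\|\P_\tau\phi\|_{L^\infty}\le\kappa h_\tau\}$, gives $\widehat\nu^\tau=\ind_{\W^\tau}\widehat\nu^{\tau+1}$. By \eqref{dens}, $\widehat\nu^0\ne0$. We set
\begin{align*}
\nu_L=\frac1{\widehat\nu^0(\W)}\sup_\tau\widehat\nu^\tau,\qquad\rho_L=\ind_\W\nu_L .
\end{align*}
Then $\ind_{\W^\tau}\nu_{N,L}\to\ind_{\W^\tau}\nu_L$ for every $\tau$, and $\rho_L$ is the law of $X_\infty^0$ under $f\,d\PP$. Invariance under $O(n)$ and $\theta$ passes to the limit. So does translation invariance, because the lattice translations become dense.

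For (ii), the periodic extensions are carried by the set $\W\subset\mathcal S'(\R^4)$. This set is closed, and it is bounded in the Besov space $B^{-2}_{\infty,\infty}$. It is therefore compact and metrizable in $\mathcal S'$. Limit points exist and inherit the invariances.
\end{proof}

\subsection{Metastability}

\begin{proof}[Proof of Theorem \ref{THM:1} \textup{(iv)}]
If $L\le e^{c/g}$, then $Le^j\le\eps_j^{-1}$ by \eqref{eps}, and $\|f\|_\infty\les1$ by \eqref{dens}. Hence \eqref{inactive} and Proposition \ref{PROP:small} give
\begin{align}\label{tail}
\rho_{N,L}\big(\|\P_j\phi\|_{L^\infty}>\tfrac14\kappa h_j\big)\les\PP(\Omega_j^c)\le\eps_j^{16}.
\end{align}
This proves the first claim for small $g$.

Let $s_*$ be the first time at which the wave reaches the boundary of $\W$. The solution exists until then, because $\W$ is bounded and the energy is conserved. By Liouville's theorem and conservation of energy, the law of $(\phi(s),\partial_s\phi(s))$ on $\{s<s_*\}$ is dominated by the initial law.

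Put $\zeta_j(s)=\|\P_j\phi(s)\|_{L^\infty}/(\kappa h_j)$. If $s_*$ is finite, then $\zeta_j(s_*)=1$ for some $j$. For this $j$, either $\zeta_j(0)>\frac14$ or
\begin{align*}
\int_0^{s_*}\ind_{\{\zeta_j(s)>1/4\}}\frac{\|\P_j\partial_s\phi(s)\|_{L^\infty}}{\kappa h_j}\,ds\ge\frac34 .
\end{align*}
For a white noise $\psi$ we have
\begin{align*}
\E\|\P_j\psi\|_{L^\infty}\le Ce^{2j}\,\E\|\P_j\psi\|_{L^2}\les L^2e^{4j}\le\eps_j^{-4}.
\end{align*}
Position and velocity are independent under the initial law. By \eqref{tail} and Markov's inequality,
\begin{align*}
\PP(s_*\le\eps_0^{-1})\les\sum_j\big(\eps_j^{16}+\eps_0^{-1}\eps_j^{12}\big)\les\eps_0^{11}.
\end{align*}
This proves the second claim for small $g$.
\end{proof}

\section{Non-triviality}\label{SEC:NT}

In this section $N=\infty$. We fix a finite $\tau$, and we set $U_j=\P_jX_\infty^1$, where $X^1$ is the first component of the solution $X$ of \eqref{SDE}.

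\subsection{The fourth cumulant}

\begin{proposition}\label{PROP:cum}
Let $\alpha_{k,j}=\E\big[(e^{-j}\pi_jU_j(0))^k\big]$. As $j\to\infty$, uniformly in $L$,
\begin{align*}
\alpha_{2,j}\to\|G\|_{\dot H^1}^2,\qquad g_j^{-1}\big(\alpha_{4,j}-3\alpha_{2,j}^2\big)\to6\|G\|_{L^4}^4 .
\end{align*}
\end{proposition}

\begin{proof}
In this proof, a random field is $O(a)$ if its $L^q(\PP)$-norm at each point is $\les_qa$, for every finite $q$. By \eqref{mom},
\begin{align*}
|\pi_sX_s-X_s|\le|X_s|^5(K/h_s)^4=O(g_s^2e^s).
\end{align*}
Likewise $\pi_jU_j-U_j=O(g_j^2e^j)$, so we may omit $\pi_j$ in $\alpha_{k,j}$.

In $\nb v_{p,s}(\pi_sX_s)$ with $p\ge3$, we bound five fields by H\"older's inequality and \eqref{mom}, and the others by $h_s/K$. This gives $O(K^{-p}g_s^2e^{3s})$. By \eqref{bds}, therefore,
\begin{align*}
-\nb V_s(\pi_sX_s)=g_s|X_s|^2X_s-2v_{1,s}*X_s+O(g_s^{1.5}e^{3s}).
\end{align*}
In particular $b_s(X_s)=O(g_s^{0.7}e^s)$, and so $X_s-Y_s=O(g_s^{0.7}e^s)$ by \eqref{slow}. We may thus replace $X_s$ by $Y_s$ on the right-hand side, at the cost $O(g_s^{1.4}e^{3s})$. It follows that $U_j(0)=y+z+O(g_j^{1.4}e^j)$, where
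\begin{align*}
y=\P_jY_{j+1}^1(0),\qquad z=\int_\tau^{j+1}\P_j\dot C_s\big(g_s|Y_s|^2Y_s^1-2v_{1,s}*Y_s^1\big)(0)\,ds=O(g_j^{0.7}e^j).
\end{align*}
The variable $y$ is Gaussian with variance $\sigma^2=(\P_jC_j)^\Ld(0)$. Expanding the moments gives
\begin{align*}
\E U_j(0)^4-3\big(\E U_j(0)^2\big)^2=4\E\big[(y^3-3\sigma^2y)z\big]+O(g_j^{1.4}e^{4j}).
\end{align*}
By Wick's theorem, only the monomial $(Y_s^1)^3$ in $z$ contributes, and
\begin{align*}
\E\big[(y^3-3\sigma^2y)Y_s^1(x)^3\big]=6(\P_jC_s)^\Ld(x)^3 .
\end{align*}
Hence
\begin{align*}
4\E\big[(y^3-3\sigma^2y)z\big]=6\int_\tau^{j+1}g_s\,\partial_s\|(\P_jC_s)^\Ld\|_{L^4}^4\,ds=6g_j\|C_j^\Ld\|_{L^4}^4+O(g_j^2e^{4j}+e^{4\tau}).
\end{align*}
Here we used that the derivative is $O(e^{4s})$, that $|g_s-g_j|\les g_j^2(1+|j-s|)^2$, and that $\P_jC_{j+1}=C_j$.

Finally, on the centered cube of side $Le^j$,
\begin{align*}
e^{-2j}C_j^\Ld(e^{-j}x)=\int_{-j}^0e^{-2j}\dot C_{j+r}^\Ld(e^{-j}x)\,dr .
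\end{align*}
By Lemma \ref{LEM:ker}, the integrand has $L^4$-norm at most $Ce^r$ and supremum at most $Ce^{2r}$. For fixed $r$ it converges in both norms, uniformly in $L$, to the kernel with symbol $|\xi|^{-2}\partial_r\chi(e^{-2r}|\xi|^2)$. By dominated convergence,
\begin{align*}
e^{-4j}\|C_j^\Ld\|_{L^4}^4\to\|G\|_{L^4}^4,\qquad e^{-2j}\sigma^2\to\int\frac{\chi(|\xi|^2)^2}{|\xi|^2}\frac{d\xi}{(2\pi)^4}=\|G\|_{\dot H^1}^2 .
\end{align*}
This completes the proof.
\end{proof}

\subsection{Almost sure asymptotic freedom}
We use the following anti-concentration inequality.

\begin{lemma}[Carbery--Wright \cite{CW}]\label{LEM:CW}
Let $S\ne0$ be a polynomial of degree at most four in jointly Gaussian variables, or an $L^2$-limit of such polynomials. Then $\PP(|S|\le\eps\|S\|_2)\le C\eps^{1/4}$ for all $\eps>0$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{THM:1} \textup{(iii)}]
Let $k\in\{2,4\}$. For $x\in(\Z/L\Z)^4$, set
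\begin{align*}
\Phi_x=\int_{x+[0,1]^4}(e^{-j}\pi_jU_j)^k\,dx'-\alpha_{k,j},\qquad \Phi=L^{-4}\sum_x|\Phi_x| .
\end{align*}
Each $\Phi_x$ is centered, by stationarity. As a function of $U_j\in L^2(x+[0,1]^4)$, it has Lipschitz constant at most $Cg_j^{-3/2}e^{-j}$. Put $\sigma_j=g_j^{-3/2}e^{-9j/10}$. By \eqref{CM} and the Cauchy--Schwarz inequality,
\begin{align*}
\Lip(\Phi_x)\le C\sigma_j,\qquad\Lip(\Phi)\le CL^{-2}\sigma_j .
\end{align*}
In particular $\E|\Phi_x|\le C\sigma_j$.

Take $\tau=0$. By \eqref{dens}, $\sqrt{\log\|f\|_\infty}\les L^2$, and so Lemma \ref{LEM:Gauss} gives $\E[f\Phi]\les\sigma_j$. Where $f\ne0$ we have $\pi_jU_j=U_j$. Since $\rho_L$ is translation invariant, we conclude that
\begin{align}\label{conc}
\int|M_{k,j}-\alpha_{k,j}|\,d\rho_L\les\sigma_j,\qquad\text{uniformly in }L .
\end{align}
The function $M_{k,j}$ is bounded and continuous on $\W\subset\mathcal S'(\R^4)$. Hence \eqref{conc} also holds for every limit point $\rho$, with $\alpha_{k,j}$ replaced by its limit along a diagonal subsequence. These limits still satisfy the conclusion of Proposition \ref{PROP:cum}, which is uniform in $L$.

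Since $\sum_j\sigma_j/g_j<\infty$, we have $M_{k,j}=\alpha_{k,j}+o(g_j)$ almost surely. Therefore, $\rho$-almost surely,
\begin{align*}
M_{2,j}\to\|G\|_{\dot H^1}^2,\qquad S_j:=g_j^{-1}\big(M_{4,j}-3M_{2,j}^2\big)-6\|G\|_{L^4}^4\to0 .
\end{align*}
As $jg_j\to1/\beta$, this proves \eqref{AF}.

For general $\tau$, the bound $\E|\Phi_0|\le C\sigma_j$ gives \eqref{AF} almost surely on $\{X^\tau_\infty\in\W^\tau\}$. The measure $\ind_{\W^\tau}\nu_L$ is absolutely continuous with respect to the law of $X_\infty^\tau$. So \eqref{AF} also holds $\nu_L$-almost everywhere.

Now let $\mu$ be a translation invariant Gaussian measure, not necessarily centered. Every real Gaussian variable satisfies $\E U^4\le3(\E U^2)^2$. By stationarity and Jensen's inequality,
\begin{align*}
\E_\mu M_{4,j}\le3(\E_\mu M_{2,j})^2\le3\E_\mu M_{2,j}^2 .
\end{align*}
Thus $\|S_j\|_{L^2(\mu)}\ge|\E_\mu S_j|\ge6\|G\|_{L^4}^4$. By Fatou's lemma and Lemma \ref{LEM:CW},
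\begin{align*}
\mu(S_j\to0)\le\liminf_j\mu(|S_j|\le\eps)\le C\eps^{1/4}
\end{align*}
for every $\eps>0$. The event $\{S_j\to0\}$ has full $\rho$-measure and is $\mu$-null.
\end{proof}

\section{Reflection positivity}\label{SEC:RP}

\subsection{Testing against discontinuous functions}
In this subsection, we show that $X=X^\tau$ can be tested against functions with jumps.

\begin{lemma}\label{LEM:rough}
Let $N\le\infty$ and $1\le t\le S<\infty$. Suppose that $\varphi:\Ld\to\R$ satisfies
\begin{align*}
\|\varphi\|_{L^\infty}\le B_0,\qquad\|\varphi\|_{L^1}\le B_1,\qquad\|\varphi(\cdot+y)-\varphi\|_{L^1}\le B_1(e^t|y|)^{1/2}\quad(y\in E_N).
\end{align*}
Then, for $q\ge2$,
\begin{align*}
\Big\|\int_\Ld\varphi X_S\,dx\Big\|_q\le C(\sqrt n+\sqrt q)\big(B_1e^t+\sqrt{B_0B_1}\,e^{-t}\big).
\end{align*}
The same holds for $S=\infty$ if $N$ is finite or $\varphi$ is smooth.
\end{lemma}

\begin{proof}
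Let $s\ge t$. Since $\int\dot C_s=0$, \eqref{A} and interpolation with the $L^\infty$-bound give
\begin{align}\label{gain}
\|\dot C_s\varphi\|_{L^1}\le CB_1e^{-2s}e^{(t-s)/2},\qquad\|\dot C_s\varphi\|_{L^2}\le C\sqrt{B_0B_1}\,e^{-2s}e^{(t-s)/4}.
\end{align}
Let $X'$ solve the same equation as $X$ on $[t,\infty)$, with the same noise increments and with $X_t'=0$. By \eqref{Lip} and \eqref{mom},
\begin{align*}
\|X_s(x)-X_s'(x)\|_q\le C(\sqrt n+\sqrt q)e^te^{(s-t)/10}.
\end{align*}
Moreover,
\begin{align*}
\int\varphi(X_S-X_S')dx=\int\varphi X_tdx-\int_t^S\ind_{\{s\ge\tau\}}\int(\dot C_s\varphi)\big(\nb V_s(\pi_sX_s)-\nb V_s(\pi_sX_s')\big)dx\,ds .
\end{align*}
By Proposition \ref{PROP:V} (i) and the first bound in \eqref{gain}, this has $L^q(\PP)$-norm at most $C(\sqrt n+\sqrt q)B_1e^t$.

The vector $\Phi=\int\varphi X_S'dx$ is odd in $W$, hence centered. As in \eqref{CM}, a shift by $\vartheta$ changes $Y_s-Y_t$ by at most $Ce^{-t}\|\vartheta\|$ in $L^2$, and $X_s'$ by at most $Ce^{-t}e^{(s-t)/10}\|\vartheta\|$. The second bound in \eqref{gain} then gives $\Lip(\Phi)\le C\sqrt{B_0B_1}e^{-t}$. Applying Lemma \ref{LEM:Gauss} to each component of $\Phi$, and then to $|\Phi|$, we obtain $\|\Phi\|_q\le C(\sqrt n+\sqrt q)\Lip(\Phi)$.

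The last claim is clear for finite $N$. For $N=\infty$, we have $\P_{S-1}(X_S-X_\infty)=0$. On the events of Proposition \ref{PROP:small}, and thus almost surely, this gives $X_S\to X_\infty$ in $H^{-2}$. Now apply Fatou's lemma.
\end{proof}

\subsection{Proof of reflection positivity}

\begin{proof}[Proof of Theorem \ref{THM:2}]
After Sections \ref{SEC:lim} and \ref{SEC:NT}, it remains to construct $\Theta_\tau$ and to prove \eqref{RP}. Constants with subscripts may now also depend on $n$, $g$ and $L$. Let $\eta$ equal $1$ on $\T^+$, $\frac12$ on its boundary, and $0$ elsewhere. On the lattice,
\begin{align}\label{split}
\phi=\eta\phi+\theta(\eta\,\theta\phi).
\end{align}

\emph{Step 1: the product $\eta\phi$ in the continuum.} Take unimodal functions $\eta_m(x_1)\in C_c^\infty((0,L/2))$ with values in $[0,1]$, equal to $1$ on $[1/m,L/2-1/m]$. For a fixed frequency $\xi$, the real and imaginary parts of $(\eta-\eta_m)e^{i\xi\cdot x}$ satisfy the hypotheses of Lemma \ref{LEM:rough} with
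\begin{align*}
t=1,\qquad B_0=1,\qquad B_1=C_\xi(1/m+1/N)^{1/2}.
\end{align*}
The same is true with $\eta_{m'}$, $m'\ge m$, in place of $\eta$.

Recall that the weights \eqref{weight} are bounded. It follows that each Fourier coefficient of $\eta_m\phi$ converges in $L^2(\ind_{\W^\tau}\nu_L)$ for every $\tau$, and almost everywhere along dyadic $m$. The limits are $\mathcal A^+$-measurable, and they define $\P_j(\eta\phi)$.

The approximation by $\eta_m$ is uniform as $N\to\infty$. Moreover, lattice sums of $\phi$ against a smooth function differ from the corresponding integrals by $o(1)$, uniformly on $\W^\tau$. Hence the joint distribution of $\phi$ and finitely many Fourier coefficients of $\eta\phi$ and $\eta\,\theta\phi$ under $\ind_{\W^\tau}\nu_{N,L}$ converges to that under $\ind_{\W^\tau}\nu_L$. In particular, \eqref{split} holds $\nu_L$-almost everywhere.

\emph{Step 2: the cutoffs.} Let $N$ be finite and $j\ge1$. The function $\varphi=\eta\,\P_j^\Ld(x-\cdot)$ satisfies the hypotheses of Lemma \ref{LEM:rough} with $t=j$, $B_0=Ce^{4j}$ and $B_1=C$. Indeed, for $j\le T$, Lemma \ref{LEM:ker} gives
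\begin{align*}
\|\varphi(\cdot+y)-\varphi\|_{L^1}\le C\min(1,e^j|y|),
\end{align*}
since $|\P_j^\Ld|$ has mass at most $Ce^j|y|$ in a slab of width $|y|\ge1/N$. For $j>T$ the bound is trivial, because $e^j|y|\ge1$ for $y\ne0$.

Lemma \ref{LEM:sup} therefore applies to $u=|\P_j(\eta X_\infty)|$, with an absolute constant $B$. We increase $n_0$ so that $c_1(B)\beta\ge5$. Then \eqref{rep} gives
\begin{align}\label{half}
\nu_{N,L}\Big(\W^\tau\cap\big\{\|\P_j(\eta\phi)\|_{L^\infty}>\tfrac18\kappa h_j\big\}\Big)\le C_\tau e^{-j}
\end{align}
whenever $T\ge\tau$. By Step 1, the same bound holds for $\nu_L$. On the lattice and in the continuum, define
\begin{align*}
\Theta_\tau(\phi)=\prod_{j\ge\tau}\chi\bigg(\frac{2\|\P_j(\eta\phi)\|_{L^\infty}}{\kappa h_j}\bigg).
\end{align*}
By \eqref{half} and the Borel--Cantelli lemma, $\Theta_\tau\uparrow1$ $\nu_L$-almost everywhere. By \eqref{split}, the product $\Theta_\tau(\phi)\Theta_\tau(\theta\phi)$ vanishes outside $\W^\tau$. It is therefore integrable.

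\emph{Step 3: positivity.} Let $F$ be a bounded continuous function of finitely many pairings of $\phi$ with elements of $C_c^\infty(\T^+)$. On the lattice, $F\Theta_\tau$ depends only on the sites with $0\le x_1\le L/2$. The Hamiltonian is $\theta$-invariant and couples only nearest neighbours. If we fix the field on the planes $x_1=0$ and $x_1=L/2$, the integral over the remaining sites is a square. Hence
\begin{align}\label{RPN}
\int(F\Theta_\tau)(\phi)\,(F\Theta_\tau)(\theta\phi)\,d\nu_{N,L}\ge0 .
\end{align}
The integrand is supported in $\W^\tau$. There, by \eqref{half}, omitting the factors with $j>S$ changes the integral by at most $C_{\tau,F}e^{-S}$. By Step 1, we may let $N\to\infty$ and then $S\to\infty$. So \eqref{RPN} holds for $\nu_L$.

The measure $\Theta_\tau\cdot(\Theta_\tau\circ\theta)\,\nu_L$ is finite and $\theta$-invariant. By density in its $L^2$-space, \eqref{RPN} extends to all bounded $\mathcal A^+$-measurable $F$. Finally, suppose that $F\cdot(F\circ\theta)$ is $\nu_L$-integrable. We apply \eqref{RPN} to $F\ind_{\{|F|\le\tau\}}$ and let $\tau\to\infty$. Dominated convergence gives \eqref{RP}.
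\end{proof}

\end{document}
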